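# Irreducible Artin groups of infinite type are acylindrically hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible Artin group of infinite type is acylindrically hyperbolic, and that all of its proper parabolic subgroups are weakly malnormal. With the known spherical cases, this settles the Acylindrical Hyperbolicity Conjecture and the Weak Malnormality Conjecture. The proof adapts the locally recognizable normal forms and the Bestvina-type inequality of Hoda and Huang to a graph that exists for every Artin group.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$, with Artin group $A$ and Coxeter group $W$. Call $s,t$ *neighbours* if $m_{st}\ge3$. The group $A$ is *irreducible* if the resulting graph is connected. A subset $T\subset S$ is *spherical* if $W_T$ is finite, and $A$ has *infinite type* if $W$ is infinite.

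The following conjectures are stated in [CMM]. For the first, see also [CM] and [Ha, Conjecture B].

* **Acylindrical Hyperbolicity Conjecture.** If $A$ is irreducible and $|S|\ge2$, then $A/Z(A)$ is acylindrically hyperbolic.
* **Weak Malnormality Conjecture.** If $T$ contains no connected component of $S$, then $A_T$ has finite intersection with one of its conjugates.

### Previous results

The first conjecture is known for:

* spherical type (Calvez–Wiest [CW]);
* Euclidean type (Calvez [Ca]);
* dimension two (Vaskou [Va]);
* some relatively extra-large groups (Goldman [Go]) and some locally reducible groups (Mastrocola [Ma]);
* all groups with some $m_{st}=\infty$ (Kato–Oguni [KO], extending Charney–Morris-Wright [CM]).

This leaves the general case in which all $m_{st}$ are finite. For example, none of these results covers $E_n$ for $n\ge10$, or the rank-four diagrams $[3,5,3]$, $[5,3,4]$ and $[5,3,5]$.

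Charney, Martin and Morris-Wright [CMM] proved the second conjecture for spherical, two-dimensional and even FC-type groups. For irreducible groups with some $m_{st}=\infty$, they showed that it holds whenever intersections of parabolic subgroups are parabolic.

In 2026 OpenAI announced a proof of the $K(\pi,1)$ conjecture [OAI] and a solution of the word problem for all Artin groups. Neither statement is known to imply the conjectures above, and we use neither.

### New results

**Theorem A.** *Let $A$ be an irreducible Artin group of infinite type. There are an action of $A$ on a connected graph and an element $\gamma\in A$ such that:*

1. *$\gamma$ is loxodromic and WPD, and has a contracting orbit. Consequently $A$ is acylindrically hyperbolic.*
2. *$A_T\cap\gamma^5A_{T'}\gamma^{-5}=\{1\}$ for all proper subsets $T,T'\subsetneq S$.*

*Moreover, $A$ has no nontrivial finite normal subgroup.*

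**Corollary B.** *Both conjectures hold. Every irreducible Artin group of infinite type is SQ-universal, and its reduced $C^*$-algebra is simple with a unique trace.*

*Proof.* An acylindrically hyperbolic group has finite centre [Os], so $Z(A)=1$ in Theorem A. The spherical cases of the two conjectures are in [CW] and [CMM, Theorem D]. Weak malnormality can be checked in each irreducible factor. By [DGO, Os], the remaining properties hold for every countable acylindrically hyperbolic group without nontrivial finite normal subgroups. ∎

### Method and credit

Hoda and Huang [HH, §3] control locally infinite complexes with two tools. One is a normal form that can be recognized locally. The other is a Bestvina-type inequality [Be]: distance along a normal form first decreases and then increases. Their complexes require conditions on 4-cycles and 6-cycles in links, which they establish for type $ABI$.

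We obtain versions of both tools without those conditions (Lemmas 5.1 and 5.2). The link conditions are replaced by an additivity rule (Lemma 3.2) coming from the action of $A$ by spherical twists. Calvez and Wiest [CW] used Garside normal forms to project onto an axis in spherical type, and Brav and Thomas [BT] related Garside length to cohomological degree.

We also need a strong form of faithfulness of the twist action, Proposition 3.1. I claim no priority for it. Its proof uses harmonic heights, an idea that I credit to [OAI], although I have not had access to that text. Section 6 gives a complete proof.

We use the following criterion.

**Criterion** ([BBF, Theorems H and I], [Os]). *Let a group that is not virtually cyclic act isometrically on a geodesic space. If it contains a loxodromic WPD element with a contracting orbit, then it is acylindrically hyperbolic.*

An orbit is *contracting* if the balls disjoint from it have nearest-point projections to it of uniformly bounded diameter. An element $\gamma$ is *WPD* if, for one (equivalently, every) point $o$ and every $r$, there is $n$ such that only finitely many group elements move both $o$ and $\gamma^no$ by at most $r$.

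## 2. The twist action

Let $A^+\subset A$ be the submonoid generated by $S$, and let $\mathbf w\in A^+$ be the lift of a reduced word for $w\in W$. The subgroup $A_T$ is the Artin group on $T$ [vdL].

For $s\neq t$ put $c_{st}=2\cos(\pi/m_{st})$. Let $V=\mathbb R^S$, ordered coordinatewise, with basis $(\alpha_s)$ and bilinear form
$$(\alpha_s,\alpha_s)=2,\qquad(\alpha_s,\alpha_t)=-c_{st}.$$
The group $W$ acts on $V$ by reflections. The form is positive definite on $V_T=\mathbb R^T$ exactly when $T$ is spherical.

We use the following construction of Heng and Licata [HL], which extends the braid group actions of Seidel and Thomas [ST].

**Theorem 2.1.** *There are a fusion category $\mathcal C$ and objects $X_{st}\in\mathcal C$ of Frobenius–Perron dimension $c_{st}$ for $s\ne t$. There are also a dg-enhanced 2-Calabi–Yau triangulated category $\mathcal D$ with an action of $\mathcal C$, and objects $P_s\in\mathcal D$, with the following properties.*

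1. *The objects $B\otimes P_s$, with $B$ simple in $\mathcal C$, are the simple objects of the finite-length heart $\mathcal H$ of a bounded t-structure. They are spherical. Putting $X_{ss}=0$, we have*
$$\operatorname{Ext}^1(B\otimes P_s,B'\otimes P_t)\cong\operatorname{Hom}_{\mathcal C}(B,B'\otimes X_{st}).$$
2. *The group $A$ acts on $\mathcal D$, commuting with $\mathcal C$. The generator $s$ acts as the product of the spherical twists in the mutually orthogonal objects $B\otimes P_s$.*

Concretely, $\mathcal C$ is built from Temperley–Lieb–Jones categories, and $\mathcal D$ consists of dg modules over a zigzag algebra in $\mathcal C$. If all $m_{st}\in\{2,3,\infty\}$, one can take $\mathcal C$ to be vector spaces.

We say that $B\otimes P_s$ has *type* $s$ and *weight* $\omega=\operatorname{FPdim}B>0$. Let $E_s$ be the direct sum of the simples of type $s$, and let $E=\bigoplus_sE_s$. Define an additive map $\dim:K_0(\mathcal D)\to V$ by $\dim P=\omega(P)\alpha_s$ for $P$ simple of type $s$.

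For $M\in\mathcal H$, let $\operatorname{soc}_sM$ and $\operatorname{top}_sM$ be the largest subobject and the largest quotient that are sums of simples of type $s$. Below, $P$ runs over the simples of type $s$. The defining triangle
$$\bigoplus_P\operatorname{Hom}^\bullet(P,Y)\otimes P\longrightarrow Y\longrightarrow sY\longrightarrow$$
and Calabi–Yau duality give the first four of the following facts.

**(D1)** We have $sP=P[-1]$. For $M\in\mathcal H$, the object $sM$ has cohomology only in degrees $0$ and $1$, and $H^1(sM)\cong\operatorname{top}_sM$. Writing $\Sigma_sM=H^0(sM)$, there is an exact sequence
$$0\to\operatorname{soc}_sM\to M\to\Sigma_sM\to\bigoplus_P\operatorname{Ext}^1(P,M)\otimes P\to0 .$$
Thus $s$ preserves $\mathcal D^{\ge0}$, and $s^{-1}$ preserves $\mathcal D^{\le0}$. The functor $\Sigma_s$ is left exact, and $H^0(sY)=\Sigma_sH^0(Y)$ for $Y\in\mathcal D^{\ge0}$.

**(D2)** For $Y\in\mathcal D^{\ge0}$, we have $s^{-1}Y\in\mathcal D^{\ge0}$ if and only if $\operatorname{Hom}(E_s,Y)=0$. Indeed, by (D1), $s\mathcal D^{\le-1}$ is the extension closure of $\mathcal D^{\le-1}$ and the simples of type $s$.

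**(D3)** Applying $s^{\pm1}$ to $Y$ does not change the multiplicity in any $H^k(Y)$ of any simple of type $t\ne s$.

**(D4)** For $M\in\mathcal H$, with lower case denoting dimensions of vector spaces,
$$(\alpha_s,\dim M)=\sum_P\omega(P)\big(\hom(P,M)-\operatorname{ext}^1(P,M)+\hom(M,P)\big).$$
Both sides are additive in $M$ and agree on simples. Hence $\dim sY=s\dim Y$ and
$$\dim\Sigma_sM=s\dim M+\dim\operatorname{top}_sM.$$

**(D5)** Let $g\in A$. If $\operatorname{Hom}(gE_t,P[k])\neq0$ for one simple $P$ of type $s$, then this holds for all of them. Indeed,
$$\operatorname{Hom}(gE_t,B\otimes P_s[k])\cong\operatorname{Hom}(g(B^*\otimes E_t),P_s[k]),$$
and $B^*\otimes E_t$ is a sum of simples of type $t$ in which every such simple occurs.

**Lemma 2.2.** *For $w\in W$ we have $\mathcal D^{\le0}\subset\mathbf w\mathcal D^{\le0}\subset\mathcal D^{\le1}$. If $ws$ is longer than $w$, then $\mathbf wE_s\in\mathcal H$.*

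*Proof.* The first inclusion follows from (D1). Assume the second for $w$. Then $\mathbf w\mathcal H$ is a tilt of $\mathcal H$ at a torsion pair, so each of its simples lies in $\mathcal H$ or in $\mathcal H[-1]$.

If $ws$ is longer than $w$ and $P$ has type $s$, then $\dim\mathbf wP=\omega(P)w\alpha_s$ is a positive multiple of a positive root. So $\mathbf wP\in\mathcal H$. Now $\mathbf ws\mathcal D^{\le0}$ is the extension closure of $\mathbf w\mathcal D^{\le0}$ and the objects $\mathbf wP[-1]$. It therefore lies in $\mathcal D^{\le1}$, and the lemma follows by induction on length. ∎

## 3. A length function and its additivity rule

For $g\in A$ put
$$|g|=\max\{k:\operatorname{Hom}(gE,E[-k])\ne0\}.$$
This is the highest cohomological degree of $gE$, and minus the lowest cohomological degree of $g^{-1}E$. It is also the least $k$ with $g\mathcal D^{\le0}\subset\mathcal D^{\le k}$. Hence
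$$|gh|\le|g|+|h|,\qquad|1|=0,\qquad|s|=1,\qquad|\mathbf w|\le1.$$

**Proposition 3.1.** *We have $|g|\le0$ if and only if $g^{-1}\in A^+$.*

The proof is in Section 6 and uses only Section 2.

**In Sections 3–5, $A$ is irreducible of infinite type.** If $|g|<0$, then $(g\mathbf w)^{-1}\in A^+$ for every $w\in W$. Exponent sums rule this out, since $W$ is infinite. Using exponent sums once more, we get
$$|g|\ge0\ \text{ for all }g,\qquad\qquad|g|=|g^{-1}|=0\ \Longrightarrow\ g=1.\tag{3.1}$$

Write
$$s\xrightarrow{\,g\,}t\qquad\text{if}\qquad\operatorname{Hom}(gE_t,E_s[-|g|])\neq0 .$$
Let $L(g)$ be the set of sources of these arrows, and $R(g)$ the set of targets. Both sets are nonempty. Note that $s\xrightarrow{1}s$ and $s\xrightarrow{s}s$.

**Lemma 3.2 (additivity).**

1. *If $s\xrightarrow{g}t\xrightarrow{h}u$, then $|gh|=|g|+|h|$ and $s\xrightarrow{gh}u$.*
2. *If $g\ne1$, then $R(g^{-1})\cap L(g)=\emptyset$.*
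3. *$R(g)=\{t\in S:|gt|>|g|\}$.*

*Proof.* (1) Put $Y=hE_u[|h|]\in\mathcal D^{\le0}$ and $Z=g^{-1}E_s[-|g|]\in\mathcal D^{\ge0}$. The first arrow says that some simple $P$ of type $t$ embeds in $H^0Z$. By the second arrow and (D5), $P$ is a quotient of $H^0Y$. Hence
$$\operatorname{Hom}(ghE_u,E_s[-|g|-|h|])=\operatorname{Hom}(Y,Z)=\operatorname{Hom}(H^0Y,H^0Z)\ne0.$$
Together with subadditivity, this proves (1).

(2) Otherwise (1) gives $0=|g^{-1}|+|g|$, contradicting (3.1).

(3) If $t\in R(g)$, apply (1) with $t\xrightarrow{t}t$. If $t\notin R(g)$, then (D2) applied to $g^{-1}E[-|g|]$ gives $|gt|\le|g|$. ∎

## 4. The element $\gamma$

Let $g\mapsto\bar g$ be the anti-automorphism of $A$ that fixes $S$, that is, word reversal. Write $t\overset{g}{\Rightarrow}u$ if both $t\xrightarrow{g}u$ and $u\xrightarrow{\bar g}t$. These double arrows compose by Lemma 3.2.

**Lemma 4.1.**

1. *If $u\ne t$, then $t\overset{u^{-1}}{\Rightarrow}t$.*
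2. *If $u_1,\dots,u_k$ are distinct neighbours of $t$ and $n=u_1^{-1}\cdots u_k^{-1}t^{-1}$, then $t\overset{n}{\Rightarrow}u_i$ for every $i$.*

*Proof.* All the elements involved are inverses of positive elements, so $|\cdot|$ vanishes on them. By (D1), $N$ embeds in $\Sigma_uN$ whenever $\operatorname{soc}_uN=0$. Taking $N=E_t$ proves (1).

For (2), put $M=\Sigma_{u_k}\cdots\Sigma_{u_1}E_t$. The object $\Sigma_{u_i}E_t$ has composition factors only of types $t$ and $u_i$. So the same observation and left exactness give embeddings
$$E_t\subset\Sigma_{u_i}E_t\subset M.$$
By (D3), $M/E_t$ has no factor of type $t$, so $E_t=\operatorname{soc}_tM$. Therefore
$$H^0(n^{-1}E_t)=\Sigma_tM\ \supset\ M/E_t\ \supset\ (\Sigma_{u_i}E_t)/E_t .$$
The last object is a sum of simples of type $u_i$. It is nonzero because $u_i$ is a neighbour of $t$. Thus $t\xrightarrow{n}u_i$.

In the opposite category $\mathcal D^{\mathrm{op}}$, the twists are the functors $s^{-1}$. The same argument there gives $\operatorname{Hom}(t^{-1}u_k^{-1}\cdots u_1^{-1}E_t,E_{u_i})\ne0$, which is $u_i\xrightarrow{\bar n}t$. ∎

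Fix $s_0\in S$ and put $S'=S\setminus\{s_0\}$. This set is nonempty.

**Lemma 4.2.** *For every $a\in S$ there is $n_a\in A$ such that $a\overset{n_a}{\Rightarrow}u$ for all $u\in S'$.*

*Proof.* Call $J\subset S$ *reachable* if some $n$ satisfies $a\overset{n}{\Rightarrow}u$ for all $u\in J$. The set $\{a\}$ is reachable. Suppose that $J$ is reachable, that $t\in J$, and that $u_1,\dots,u_k\notin J$ are distinct neighbours of $t$. By the two parts of Lemma 4.1, the set $(J\setminus\{t\})\cup\{u_1,\dots,u_k\}$ is reachable.

Think of $J$ as a set of tokens. The move with $k=1$ slides a token to an empty neighbour. On a connected graph, slides connect any two sets of the same size: fill or empty a leaf of a spanning tree as required, delete that leaf, and induct.

If $1\le|J|\le|S|-2$, slide to a position in which some token has two empty neighbours. The move with $k=2$ then increases $|J|$. So every set of size $|S|-1$ is reachable. ∎

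**Proposition 4.3.** *There is $\gamma\in A$ with $|\gamma|>0$ and $|\gamma^{-1}|>0$ such that*
$$s_0\xrightarrow{\,\gamma\,}s_0\qquad\text{and}\qquad u\xrightarrow{\,\gamma^{-1}}u'\quad\text{for all }u,u'\in S'.$$

*Proof.* We first show that for any $g\in A$ and $b\in S$, we have $b\in R(gb^i)$ for all large $i$. Since $|b^i|=i$, the numbers $|gb^i|$ are unbounded. Choose $i$ with $|gb^i|>|gb^{i-1}|$. If $R(gb^i)$ contained some $u\neq b$, then $u\xrightarrow{b^{-1}}u$ would give $|gb^{i-1}|=|gb^i|$. So $b\in R(gb^i)$. This persists for larger $i$ because $b\xrightarrow{b}b$. Symmetrically, $b\in L(b^ig)$ for all large $i$.

Choose distinct $a,b\in S$ and put
$$h=n_a^{-1}\,b^i\,a^{-j}\,n_b ,$$
with $i,j$ large and $h$ of exponent sum zero. Increasing both $i$ and $j$ by one changes $h$, so we may assume $h\ne1$.

We have $b\in R(n_a^{-1}b^i)$, and $b\xrightarrow{a^{-j}}b\xrightarrow{n_b}u$ for every $u\in S'$. Thus $S'\subset R(h)$. The same reasoning applies to $h^{-1}=n_b^{-1}a^jb^{-i}n_a$, and to the reversed words. Hence
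$$S'\subset R(h^{\pm1}),\qquad S'\subset L(\bar h^{\pm1}).$$
Lemma 3.2(2) now forces $L(h^{\pm1})=R(\bar h^{\pm1})=\{s_0\}$. Therefore
$$s_0\xrightarrow{h^{\pm1}}u\qquad\text{and}\qquad u\xrightarrow{\bar h^{\pm1}}s_0\qquad\text{for all }u\in S'.$$

Put $\gamma=h\bar h$, so that $\gamma^{-1}=\bar h^{-1}h^{-1}$. Composing gives the required arrows. We have $\gamma\ne1$ because $L(\bar h)\ne L(h^{-1})$. Since $\gamma$ has exponent sum zero, neither $\gamma$ nor $\gamma^{-1}$ lies in $A^+$. Proposition 3.1 gives $|\gamma^{\pm1}|>0$. ∎

## 5. Normal forms and the proof of Theorem A

### The graph

For $x\in A$ define $\delta_x:A\to\mathbb Z$ by $\delta_x(g)=|x^{-1}g|$. Let $\mathcal F$ be the set of functions
$$f=\max(\delta_{x_1}+k_1,\dots,\delta_{x_n}+k_n),\qquad n\ge1,\ x_i\in A,\ k_i\in\mathbb Z .$$
Each $f\in\mathcal F$ is bounded below and satisfies $f(gh)\le f(g)+|h|$. The group $A$ acts on $\mathcal F$ by translation, with $a\delta_x=\delta_{ax}$.

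We have $\max(\delta_x-\delta_y)=|x^{-1}y|$, attained at $y$. So differences of functions in $\mathcal F$ are bounded, and
$$d(f,f')=\max(f-f')-\min(f-f')$$
is an invariant metric on $\mathcal F$ modulo constants. In particular,
$$d(\delta_x,\delta_y)=|x^{-1}y|+|y^{-1}x|.$$
By (3.1), we may identify $x\in A$ with the class of $\delta_x$.

Let $\mathcal X$ be the graph whose vertices are the classes in $\mathcal F$ modulo constants, with edges joining classes at distance $1$. Consider the functions $\max(f,f'+k)$ for integers $k$ from $\min(f-f')$ to $\max(f-f')$. Consecutive ones are at distance at most $1$, and they lead from $f$ to $f'$ in $d(f,f')$ steps. So $d$ is the graph metric, and these vertices form a geodesic.

We call this geodesic the *normal form* $[f,f']$. It is equivariant, and as a set it is symmetric in $f$ and $f'$.

For $f\in\mathcal F$ and $g\in A$ put
$$R(f,g)=\{t\in S:f(gt)>f(g)\}.$$
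By Lemma 3.2(3), this is the union of the sets $R(x_i^{-1}g)$ over those terms of $f$ that attain the maximum at $g$. So it is nonempty, and Lemma 3.2(1) gives
$$t\in R(f,g),\quad t\xrightarrow{h}u\qquad\Longrightarrow\qquad f(gh)=f(g)+|h|,\quad u\in R(f,gh).\tag{5.1}$$

**Lemma 5.1 (local recognition).** *If $R(f,g)\cup R(f',g)=S$, then $g\in[f,f']$.*

*Proof.* Normalize so that $f(g)=f'(g)=0$. For every $h\in A$, the set $L(h)$ meets $R(f,g)$ or $R(f',g)$. By (5.1), $\max(f,f')(gh)=|h|$. Thus $\max(f,f')=\delta_g$. ∎

Put $p=|\gamma|$, $q=|\gamma^{-1}|$ and $\ell=p+q\ge2$. Proposition 4.3 and additivity give $d(\gamma^i,\gamma^j)=\ell\,|i-j|$. So $\gamma$ is loxodromic.

**Lemma 5.2 (Bestvina-type inequality).** *For every $f\in\mathcal F$ there is a least integer $\pi(f)$ such that $s_0\in R(f,\gamma^{\pi(f)})$. Moreover:*

* *if $k\ge\pi(f)$, then $s_0\in R(f,\gamma^k)$ and $f(\gamma^{k+1})=f(\gamma^k)+p$;*
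* *if $k\le\pi(f)-2$, then $S'\subset R(f,\gamma^k)$ and $f(\gamma^{k+1})=f(\gamma^k)-q$.*

*Proof.* Apply (5.1) and Proposition 4.3. If $s_0\in R(f,\gamma^k)$, then $s_0\in R(f,\gamma^{k+1})$ and $f(\gamma^{k+1})=f(\gamma^k)+p$. Otherwise $R(f,\gamma^k)$ meets $S'$, so $S'\subset R(f,\gamma^{k-1})$ and $f(\gamma^{k-1})=f(\gamma^k)+q$. Since $f$ is bounded below and $p,q>0$, neither alternative can hold for all $k\in\mathbb Z$. ∎

Clearly $\pi(\gamma f)=\pi(f)+1$. Also $\pi(1)=0$, because $s_0\in R(1)$ while $s_0\notin R(\gamma^{-1})$ by Lemma 3.2(2). Lemmas 5.1 and 5.2 combine to give
$$\pi(f)\le k\le\pi(f')-2\qquad\Longrightarrow\qquad\gamma^k\in[f,f'].\tag{5.2}$$
Counting the vertices of $[f,f']$, we obtain
$$|\pi(f)-\pi(f')|\le d(f,f')+2.\tag{5.3}$$

### Acylindrical hyperbolicity

*The orbit $O=\langle\gamma\rangle$ is contracting.* Let $z$ be a point of the metric graph $\mathcal X$, and let $f$ be a vertex within $1/2$ of $z$. If $n\ge\pi(f)+2$ or $n\le\pi(f)-3$, then (5.2) puts another point of $O$ on $[f,\gamma^n]$. That point is closer to $f$ than $\gamma^n$ is, by at least $2$. So every point $\gamma^n$ of $O$ nearest to $z$ satisfies
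$$\pi(f)-2\le n\le\pi(f)+1.$$

Let $z',f'$ be another such pair. If $|\pi(f)-\pi(f')|\ge3$, then $[f,f']$ contains two points of $O$. Hence $d(f,f')\ge d(f,O)+2$, and so $d(z,z')>d(z,O)$. Therefore $|\pi(f)-\pi(f')|\le2$ whenever $z'$ lies in a ball about $z$ disjoint from $O$. The projection of such a ball has diameter at most $7\ell$.

*The element $\gamma$ is WPD.* Let $r\in\mathbb N$ and $n=2r+6$. Suppose that $a\in A$ moves both $1$ and $\gamma^n$ by at most $r$. By (5.3),
$$\pi(a^{-1})\le r+2\le\pi(a^{-1}\gamma^n)-2 .$$
By (5.2) and equivariance, $a\gamma^{r+2}\in[1,\gamma^n]$. So there are at most $n\ell+1$ possibilities for $a$.

A standard parabolic subgroup of rank two contains $\mathbb Z^2$ or a nonabelian free group. So $A$ is not virtually cyclic, and the Criterion proves Theorem A(1).

### Parabolic subgroups and finite normal subgroups

**Lemma 5.3.** *Let $a,y\in A$ and $k\in\mathbb Z$. If $\pi(a^j)\le k\le\pi(a^jy)-2$ for all $j\in\mathbb Z$, then $a=1$.*

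*Proof.* Put $b=\gamma^{-k}a\gamma^k$. By Lemma 5.2, for all $j$ we have
$$s_0\in R(a^j\gamma^k),\qquad S'\subset R(y^{-1}a^j\gamma^k).$$
The set $L(b)$ contains $s_0$ or meets $S'$. So, for $c=1$ or for $c=y^{-1}$, additivity gives
$$|ca^{j+1}\gamma^k|=|ca^j\gamma^k|+|b|\qquad\text{for all }j\in\mathbb Z.$$
Lengths are nonnegative, so $|b|=0$. The same argument for $a^{-1}$ gives $|b^{-1}|=0$. By (3.1), $b=1$. ∎

**Lemma 5.4.** *If $T\subsetneq S$ and $a\in A_T$, then $-1\le\pi(a)\le2$.*

*Proof.* Let $g\in A_T$. By (D3), the cohomology of $g^{\pm1}E$ in nonzero degrees has only factors with types in $T$. So $L(g)\cup R(g)\subset T$ whenever $|g|>0$.

Suppose $\pi(a)\ge3$. Then $a\ne\gamma$ and $S'\subset R(a^{-1}\gamma)$, so $L(\gamma^{-1}a)=\{s_0\}$. Apply additivity to
$$a=\gamma\cdot\gamma^{-1}a,\qquad a^{-1}=a^{-1}\gamma\cdot\gamma^{-1}.$$
We get $|a^{\pm1}|>0$, $s_0\in L(a)$ and $S'\subset R(a^{-1})$. Thus $T=S$, a contradiction.

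Suppose $\pi(a)\le-2$. Then $a\neq\gamma^{-1}$ and $s_0\in R(a^{-1}\gamma^{-1})$, so $L(\gamma a)\subset S'$. Apply additivity to
$$a=\gamma^{-1}\cdot\gamma a,\qquad a^{-1}=a^{-1}\gamma^{-1}\cdot\gamma.$$
We get $|a^{\pm1}|>0$, $S'\subset L(a)$ and $s_0\in R(a^{-1})$. Again $T=S$. ∎

Let $a\in A_T\cap\gamma^5A_{T'}\gamma^{-5}$. Lemma 5.4 gives $\pi(a^j)\le2$ and
$$\pi(a^j\gamma^5)=5+\pi(\gamma^{-5}a^j\gamma^5)\ge4$$
for all $j$. By Lemma 5.3, $a=1$.

Finally, let $K$ be a finite normal subgroup. Then $\pi(K)$ is finite and $\pi(K\gamma^n)=n+\pi(K)$. Lemma 5.3, with $y=\gamma^n$ and $n$ large, gives $K=1$.

This proves Theorem A, subject to Proposition 3.1.

## 6. Proof of Proposition 3.1

In this section $A$ is any Artin group. Write $g\preceq h$ if $g^{-1}h\in A^+$. For spherical $T$, the group $A_T$ is a lattice under its prefix order, and $s\vee t=\Delta_{st}$ [BS]. Here $\Delta_T$ is the lift of the longest element of $W_T$. Inside a coset of $A_T$, we always use the order defined by $A_T^+$.

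A subset of $A$ is *connected* if it spans a connected subgraph of the Cayley graph.

For $Y\in\mathcal D$ put
$$\Omega=\Omega(Y)=\{g\in A:g^{-1}Y\in\mathcal D^{\ge0}\}.$$
We must show that $\Omega(E)=(A^+)^{-1}$. The main step is to prove that every $\Omega(Y)$ is connected.

For $g\in\Omega$ put $M_g=H^0(g^{-1}Y)$ and $x(g)=\dim M_g$. By (D1) and (D2), the set $\Omega$ is closed downwards, and
$$M_{gs^{-1}}=\Sigma_sM_g,\qquad\qquad gs\in\Omega\iff\operatorname{soc}_sM_g=0.$$
If $g$ and $g'=gs^{\pm1}$ both lie in $\Omega$, then (D3) and (D4) give
$$x(g')_t=x(g)_t\quad(t\ne s),\qquad x(g)_s+x(g')_s\ge\sum_{t\ne s}c_{st}\,x(g)_t.\tag{6.1}$$

**Lemma 6.1.**

1. *If $gs,gt\in\Omega$, then $g\mathbf w\in\Omega$ for all $w\in W_{\{s,t\}}$.*
2. *Let $Q$ be a left coset of $A_T$, with $T$ spherical. Any two elements of $Q\cap\Omega$ are joined by a path in $Q\cap\Omega$ and have a common upper bound there.*

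*Proof.* (1) Induct on the length of $w$. Suppose that $g\mathbf w\in\Omega$ and that $wu$ is longer than $w$, where $u\in\{s,t\}$. By Lemma 2.2 and (D3), $\mathbf wE_u$ is an iterated extension of simples of types $s$ and $t$. Hence $\operatorname{Hom}(\mathbf wE_u,g^{-1}Y)=0$. By (D2), $g\mathbf wu\in\Omega$.

(2) Two elements of $Q\cap\Omega$ have a common lower bound $b\in Q$, which gives the path. It remains to show that $bu,bv\in\Omega$, with $u,v\in A_T^+$, implies $b(u\vee v)\in\Omega$.

Induct on the word length of $u\vee v$. We may assume that $u$ begins with $s$ and $v$ begins with $t$. If $s=t$, apply induction at $bs$. Otherwise $b\Delta_{st}\in\Omega$ by (1). Induction at $bs$ and at $bt$ puts $b(u\vee\Delta_{st})$ and $b(v\vee\Delta_{st})$ in $\Omega$. Induction at $b\Delta_{st}$ finishes the proof. ∎

### Convexity in a spherical coset

Let $Q$ be a left coset of $A_T$ that meets $\Omega$, with $T$ spherical. By (D3), the coordinates of $x(g)$ outside $T$ are constant on $Q\cap\Omega$. The *harmonic vector* of $Q$ is the unique $y\in V$ that has those coordinates and is orthogonal to $V_T$. Call $g\in Q\cap\Omega$ *low* if $x(g)_t<y_t$ for some $t$.

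**Lemma 6.2.** *Suppose that $Q$ contains a low element.*

1. *The low elements of $Q$ form a connected set.*
2. *If $g\in Q\cap\Omega$, $t\in T$ and $x(g)_t=y_t$, then $gA_{T\setminus\{t\}}$ contains a low element.*

In (2), the smaller coset again has harmonic vector $y$.

*Proof.* **Step 1: a cone complex.** Let
$$C=\{\xi\in V_T:(\xi,\alpha_t)\ge0\text{ for all }t\in T\}.$$
Form a complex $K$ from $(Q\cap\Omega)\times C$ by identifying $(g,\xi)$ with $(g',\xi)$ whenever $g^{-1}g'$ lies in the subgroup generated by $\{t\in T:(\xi,\alpha_t)=0\}$. By (D3), the function
$$\Phi[g,\xi]=(\xi,x(g))$$
is well defined. It is linear on each cone.

The rays of $K$ correspond to the cosets $gA_{T\setminus\{t\}}$ with $g\in Q\cap\Omega$. On such a ray, $\Phi$ has the sign of $x(g)_t-y_t$, because $y\perp V_T$ and $x(g)-y\in V_T$. Call two rays *adjacent* if their cosets share an element of $\Omega$.

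Suppose that two rays are joined by a piecewise linear path that avoids the origin and satisfies $\Phi<0$. Choosing a negative ray in the closure of each open cone along the path, we get a chain of successively adjacent negative rays between them. The same holds with "$\Phi\le0$" and "nonpositive rays".

**Step 2: apartments.** For $h\in Q\cap\Omega$, define $\iota_h:V_T\to K$ by
$$\iota_h(s_1\cdots s_k\,\xi)=[hs_1^{-1}\cdots s_k^{-1},\xi]\qquad(\xi\in C,\ \ s_1\cdots s_k\text{ reduced in }W_T).$$
This is well defined, as one sees by factoring through the shortest representative modulo the stabilizer of $\xi$. It is continuous.

Let $\mathcal N_h$ be the set of subobjects $N\subset M_h$ such that $M_h/N$ has only factors with types in $T$. Define the convex function
$$\Phi_h(\xi)=\max_{N\in\mathcal N_h}(\xi,\dim N)\qquad(\xi\in V_T).$$
Support functions of this kind, and their behaviour under reflection functors, appear in [BK]. We claim that for $s\in T$ and $(\xi,\alpha_s)\le0$,
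$$\iota_h(\xi)=\iota_{hs^{-1}}(s\xi),\qquad\Phi_h(\xi)=\Phi_{hs^{-1}}(s\xi).\tag{6.2}$$
The first equality holds because $\xi$ lies in a chamber $wC$ for which $w$ has a reduced word beginning with $s$.

For the second, put $N^\circ=\ker(N\to\operatorname{top}_sN)$. Then $\operatorname{top}_sN^\circ=0$, since simples of type $s$ have no extensions with each other. Also $(\xi,\dim N^\circ)\ge(\xi,\dim N)$. So $\Phi_h(\xi)$ is attained at some $N$ with $\operatorname{top}_sN=0$. For this $N$ we have $\Sigma_sN\in\mathcal N_{hs^{-1}}$ and $\dim\Sigma_sN=s\dim N$. This proves "$\le$".

Conversely, let $N'\in\mathcal N_{hs^{-1}}$. Since $h\in\Omega$, we have $\operatorname{soc}_sN'=0$. So $s^{-1}N'\in\mathcal H$ by (D1) and (D2). The composite $N'\to\Sigma_sM_h\to sM_h$ gives a map $\varphi:s^{-1}N'\to M_h$ for which $\Sigma_s\varphi$ is injective. Thus $\Sigma_s\ker\varphi=0$, and $\ker\varphi$ is a sum of simples of type $s$. The image of $\varphi$ lies in $\mathcal N_h$ and has dimension vector $s\dim N'-\lambda\alpha_s$ with $\lambda\ge0$. This proves "$\ge$".

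The functions $\Phi\circ\iota_h$ and $\Phi_h$ agree on $C$. By (6.2) and induction on length in $W_T$,
$$\Phi\circ\iota_h=\Phi_h.\tag{6.3}$$

**Step 3: moving up.** Suppose $h,hs\in Q\cap\Omega$. By (6.2), the points $\iota_h(\xi)$ with $(\xi,\alpha_s)\ge0$ lie in $\iota_{hs}(V_T)$. If $(\xi,\alpha_s)<0$, move $\xi$ in the direction $\alpha_s$ until it reaches the wall $\alpha_s^\perp$.

The function $\Phi_h$ does not increase along this segment. Indeed, on this half-space it is the maximum of the functions $(\,\cdot\,,\dim N^\circ)$. Since $\operatorname{soc}_sM_h=0$, (D4) gives
$$(\alpha_s,\dim N^\circ)=-\sum_P\omega(P)\operatorname{ext}^1(P,N^\circ)\le0.\tag{6.4}$$

By Lemma 6.1(2), repeated moves of this kind bring any two points of $K$ into a common apartment $\iota_h(V_T)$ without increasing $\Phi$. The set $\{\Phi_h<0\}$ is convex. So any two negative rays are joined by a chain of adjacent negative rays.

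The coset of a negative ray meets $\Omega$ in a set of low elements, and this set is connected by Lemma 6.1(2). This proves (1).

**Step 4: avoiding the origin.** For (2), we must move nonzero points satisfying only $\Phi\le0$. The segment in Step 3 meets the origin only if $\xi$ is a negative multiple of $\alpha_s$. Suppose that this happens and that $\Phi_h(\xi)\le0$.

Then $(\alpha_s,\dim N)\ge0$ for all $N\in\mathcal N_h$. By (6.4), $\operatorname{Ext}^1(E_s,N^\circ)=0$, so $N\cong N^\circ\oplus\operatorname{top}_sN$. Since $\operatorname{soc}_sN=0$, we get $N=N^\circ$. Thus $(\alpha_s,\dim N)=0$ for every $N\in\mathcal N_h$.

The set $\mathcal N_h$ consists of all subobjects that contain its least member $N_0$. Hence every composition factor of $M_h/N_0$ has type in
$$T_1=\{u\in T:(\alpha_s,\alpha_u)=0\}.$$
It follows that $\Phi_h$ is linear on $V'=V_T\cap V_{T_1}^\perp$ and vanishes on $\mathbb R\alpha_s\subset V'$.

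If $s$ has a neighbour in $T$, then $V'$ has dimension at least two. In that case we can move from $\xi$ to $\alpha_s$ inside $V'\setminus\{0\}$ while keeping $\Phi_h\le0$. We use this detour in place of the segment.

**Step 5: proof of (2).** We induct on $|T|$.

*Suppose $|T|=1$.* We show that there is no zero ray. Move a point of a zero ray upwards, jumping from $\xi$ to $-\xi$ whenever Step 4 applies. Its value remains zero. A negative point never needs such a jump, again by Step 4. So some $\Phi_h$ is zero on one ray of the line $V_T$ and negative on the other. This contradicts convexity.

*Suppose $T$ is disconnected.* Let $T_0$ be the component containing $t$. Write a low element as $ga_0a_1$, with $a_0\in A_{T_0}$ and $a_1\in A_{T\setminus T_0}$. These factors commute. By (D3), both $ga_0$ and $ga_1$ lie in $\Omega$, and one of them is low. If $ga_1$ is low, we are done. Otherwise apply induction to $gA_{T_0}$, whose harmonic vector agrees with $y$ on $T_0$.

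*Suppose $T$ is connected and $|T|\ge2$.* Take a nonzero point on the zero ray $v_0=gA_{T\setminus\{t\}}$, and a point on a negative ray. Steps 3 and 4 move them into a common apartment without meeting the origin. There, the segment between them has $\Phi<0$ except possibly at its first endpoint.

So a chain of adjacent nonpositive rays $v_0,\dots,v_n$ joins $v_0$ to a negative ray. Take a shortest such chain. If $n\ge2$, then $v_{n-2}$ and $v_{n-1}$ are zero rays, and the coset $v_{n-1}$ contains a low element. Induction in that coset gives a low element of $v_{n-2}\cap v_{n-1}$. Then $v_{n-2}$ is adjacent to a negative ray, which shortens the chain. Hence $n=1$, and $v_0$ contains a low element. ∎

### Peak reduction

For $g\in\Omega$, consider the vectors $y$ with
$$0\le y\le x(g),\qquad(y,\alpha_s)\le0\ \text{ for all }s\in S.$$
They form a nonempty compact set that is closed under coordinatewise maxima. Let $y(g)$ be its greatest element. It depends monotonically on $x(g)$. Define
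$$U(g)=\{s:y(g)_s<x(g)_s\},\qquad\operatorname{ht}(g)=\sum_sy(g)_s .$$

For $s\in U(g)$ we have $(y(g),\alpha_s)=0$, since otherwise we could increase $y(g)_s$. The set $U(g)$ is spherical. Otherwise Perron–Frobenius would give a nonzero $v\ge0$ supported on $U(g)$ with all $(v,\alpha_s)\le0$, and we could add a small multiple of $v$ to $y(g)$.

Thus $y(g)$ is the harmonic vector of $gA_{U(g)}$. It is determined by $U(g)$ and its coordinates outside $U(g)$. These coordinates are nonnegative integer combinations of finitely many positive weights. So only finitely many heights lie below any given bound.

**Lemma 6.3.** *Let $g$ and $g'=gs^{\pm1}$ lie in $\Omega$, with $y(g')\le y(g)=y$. Then $T=U(g)\cup\{s\}$ is spherical, and $gA_T$ has harmonic vector $y$. Its low elements have height less than $\operatorname{ht}(g)$.*

*Proof.* The first two claims are clear if $s\in U(g)$. Otherwise $x(g)_s=y_s$, and (6.1) gives
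$$x(g')_s-y_s\ \ge\ -(y,\alpha_s)+\sum_{t\ne s}c_{st}\big(x(g)_t-y_t\big).$$
Every term on the right is nonnegative. If all of them vanish, then $(y,\alpha_s)=0$ and $s$ commutes with $U(g)$, which proves both claims. If not, then $x(g')\ge x(g)$, with strict inequality at $s$. So $y(g')=y$ and $T=U(g')$, which again proves both claims.

Let $a\in gA_T\cap\Omega$, and let $z$ be the coordinatewise positive part of $y(a)-y$. Then $z\in V_T$, and
$$(z,\alpha_t)\le(y(a)-y,\alpha_t)\le0\qquad\text{whenever }z_t>0.$$
So $(z,z)\le0$, which forces $z=0$. Thus $y(a)\le y$. If $a$ is low, the inequality is strict in some coordinate. ∎

**Proposition 6.4.** *Any two elements of $\Omega(Y)$ are joined by a path in $\Omega(Y)$.*

*Proof.* Every finite path in the Cayley graph lies in $\Omega(Y[-n])$ for large $n$. So it suffices to prove the following for every $Y$: a path in $\Omega(Y)$ with endpoints in
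$$\Omega(Y[1])=\{g\in\Omega(Y):x(g)=0\}$$
can be replaced by a path in $\Omega(Y[1])$ with the same endpoints.

Suppose that the maximal height $H$ on the path is positive. Take a subpath $g_0,\dots,g_k$, with $k\ge2$, whose interior vertices have height $H$ and whose endpoints have smaller height. By (6.1), consecutive vectors $x(g_i)$ are comparable, and hence so are consecutive vectors $y(g_i)$. Therefore $y(g_i)$ has a constant value $y$ on the interior, and $y(g_0),y(g_k)\le y$.

For $1\le i\le k$, Lemma 6.3 gives a spherical coset $Q_i$ containing $g_{i-1}$ and $g_i$, with harmonic vector $y$. For $0<i<k$ we have
$$g_iA_{U(g_i)}\subset Q_i\cap Q_{i+1}.$$
The element $g_0$ is low in $Q_1$, since $x(g_0)\ge y$ would force $y(g_0)\ge y$. Likewise $g_k$ is low in $Q_k$.

Repeated use of Lemma 6.2(2) gives a low element $a_1\in g_1A_{U(g_1)}$. This element lies in $Q_2$, so in the same way there is a low element $a_2\in g_2A_{U(g_2)}$, and so on. By Lemma 6.2(1), consecutive terms of
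$$g_0,\ a_1,\ \dots,\ a_{k-1},\ g_k$$
are joined by paths of low elements. All of these have height less than $H$.

Treating every such subpath lowers the maximal height. After finitely many rounds we obtain a path $g_0,\dots,g_m$ on which $y(g_i)=0$ throughout.

Now $M_{g_i}$ has only factors with types in the spherical set $U(g_i)$. Put $g_i'=g_i\Delta_{U(g_i)}^{-1}$. In the coset $g_iA_{U(g_i)}$ we have $0\in\mathcal N_{g_i}$, so $\Phi_{g_i}$ vanishes on $-C$. By (6.3), $x(g_i')=0$.

The endpoints of the path are unchanged, since $U$ is empty there. By Lemma 6.3, the elements $g'_{i-1}$ and $g'_i$ lie in a common spherical coset. Lemma 6.1(2), applied to $Y[1]$, joins them within $\Omega(Y[1])$. ∎

*Proof of Proposition 3.1.* We have $|g|\le0$ if and only if $g\in\Omega(E)$. By (D1), $(A^+)^{-1}\subset\Omega(E)$. Since $\Omega(E)$ is connected, it remains to prove that
$$\beta\in A^+,\quad\beta^{-1}s\in\Omega(E)\qquad\Longrightarrow\qquad\beta\in sA^+.$$

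Induct on the word length of $\beta$. We have $\beta\ne1$, because $s^{-1}E_s=E_s[1]\notin\mathcal D^{\ge0}$. So $\beta\in tA^+$ for some $t\in S$, and we may assume $t\ne s$.

By Lemma 6.1(1), the elements
$$\beta^{-1}t,\quad\beta^{-1}ts,\quad\beta^{-1}tst,\quad\dots,$$
with up to $m_{st}$ appended letters, all lie in $\Omega(E)$. Successive applications of the induction hypothesis put each of them in $(A^+)^{-1}$. Exponent sums force $m_{st}<\infty$, and then $\beta\in\Delta_{st}A^+\subset sA^+$. ∎

This completes the proof of Theorem A.
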